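\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\kk}{\mathbf k}
\newcommand{\bk}{\overline{\mathbf k}}
\newcommand{\fR}{\mathfrak R}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\MU}{X_{12}^{\mathrm{MU}}}
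\newcommand{\tM}{\widetilde M}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Rational and stably rational forms of Mori fiber spaces]{Rational and stably rational forms of Mori fiber spaces with many symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field of characteristic zero, we find all rational forms of the Mori fiber spaces in Umemura's classification of the maximal connected algebraic subgroups of the space Cremona group. Outside the family of quadric fibrations, stably rational forms are rational. For the quadric fibrations with four singular fibers, one of them defined over the base field, we prove that stable rationality is equivalent to universal $\mathrm{CH}_0$-triviality. It follows that every real threefold $x^2+y^2+z^2=u\,p(u)$, with $p$ a positive quadratic polynomial, is stably rational but not rational.
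\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{What is known}
The work of Umemura and Mukai \cite{Ume,MU}, revisited by Blanc--Fanelli--Terpereau \cite{BFT}, describes the maximal connected algebraic subgroups of $\Bir(\p^3_\CC)$. Up to conjugacy they are the groups $\Aut^\circ(X)$, where $X$ is one of the following Mori fiber spaces. We keep the labels, notation and parameter ranges of \cite[Theorem 1.1 and Remark 1.2]{TZ}, and call this \emph{Umemura's list}.
\begin{itemize}
\item (a)--(e): the $\p^1$-bundles $\mathcal F_a^{b,c}$, $\mathcal P_b$, $\mathcal U_a^{b,c}$, $\mathcal S_b$ and $\mathcal V_b$.
\item (f), (g): the toric fibrations $\mathcal W_b\to\p(1,1,2)$ and $\mathcal R_{(m,n)}\to\p^1$.
\item (h): the quadric fibrations $\QQ_g\to\p^1$ with equation $x_0^2-x_1x_2=g(u_0,u_1)x_3^2$, where $g$ is a binary form of even degree with at least four roots of odd multiplicity.
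\item (i)--(l), (n): the Fano threefolds $\p^3$, $Q_3$, $\p(1,1,1,2)$, $\p(1,1,2,3)$, the quintic del Pezzo threefold $Y_5$ and the Mukai--Umemura threefold $\MU$.
\end{itemize}

Terpereau and Zimmermann \cite{TZ} observed that a rational $\kk$-form of one of these varieties gives a maximal connected algebraic subgroup of $\Bir(\p^3_\kk)$. They showed that in several families only the trivial form is rational, for any $\kk$ of characteristic zero. They treated the other families over $\R$, with one gap: they left undecided the rationality of the real forms
\[
\mathcal T_g\colon\quad x_0^2+x_1^2+x_2^2=g(u_0,u_1)x_3^2 ,
\]
which fill the columns marked ``?'' in \cite[Theorem 1.11]{TZ}.

The difficult case is the one with affine equation $x^2+y^2+z^2=u\,p(u)$, where $p$ is positive on $\R$. The real locus is then connected, and the obstructions coming from intermediate Jacobians vanish. Colliot-Th\'el\`ene and Pirutka \cite{CTP} gave a cohomological criterion for these threefolds to be universally $\mathrm{CH}_0$-trivial and verified it in many cases. They asked whether they are rational, stably rational or retract rational, singling out $p=u^2+1$. Benoist and Pirutka \cite{BP} showed that over a non-archimedean real closed field some are not stably rational, already when $\deg p=2$. They note that over $\R$ none was known to be stably rational, and none to be irrational.

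\subsection{What we do}
We complete the determination of the rational forms, for all families and over every field of characteristic zero. We then ask which forms are stably rational. The answer differs from the previous one, and only in family (h). In particular, we settle the three questions of Colliot-Th\'el\`ene and Pirutka for every quadratic $p$.

Stable rationality is proved in Section \ref{sec:stable} by linear algebra on an elliptic curve. We consider the variety of solutions of a reduced norm equation and parametrize it in two ways.

Irrationality is proved in Section \ref{sec:obstruction}, independently. Suppose that a tower of blow-ups over $\kk$ resolves a birational map to $\p^3$. We imitate this tower symplectically on a real threefold whose real locus is disconnected. A certain sum of Gromov--Witten invariants is then equal to $1$ and is also even.

Gromov--Witten theory has been applied to rationality problems in \cite{KKPY}, whose results we do not use. Our comparison of the two towers adapts the triangularity argument of Maulik--Pandharipande \cite{MP} and Hu--Li--Ruan \cite{HLR}.

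\subsection{Statement of our main results}
Throughout, $\kk$ is a field of characteristic zero, and \emph{rational} means rational over $\kk$.

\begin{theorem}[see Section \ref{sec:proofs} for the proof]\label{th:others}
Let $\overline X$ be a member of Umemura's list over $\bk$, outside family {\rm(h)}. For a $\kk$-form of $\overline X$, being rational, being stably rational and having a smooth $\kk$-point are equivalent. Up to isomorphism, the forms with these properties are parametrized as follows.
\[
\begin{array}{|l|l|}
\hline
\overline X&\text{rational $\kk$-forms}\\
\hline
(\p^1)^3&\text{cubic \'etale $\kk$-algebras}\\
\mathcal F_0^{b,\pm b}\ (b\ge1),\quad \mathcal S_1&\text{quadratic \'etale $\kk$-algebras}\\
\mathcal S_b\ (b\geq3\text{ odd}),\quad Q_3,\quad Y_5&\text{quaternion $\kk$-algebras}\\
\MU&\text{quaternion $\kk$-algebras for which $5$ is a reduced norm}\\
\text{all other cases}&\text{the trivial form only}\\
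\hline
\end{array}
\]
\end{theorem}

Let $D$ be a quaternion $\kk$-algebra and $D^0$ its space of pure quaternions. For a binary form $h\in\kk[u_0,u_1]$ of degree $2n$, put
\[
\QQ_{D,h}=\{x^2=h(u_0,u_1)\,x_3^2\}\subset\p\big(D^0\otimes\OO_{\p^1}\oplus\OO_{\p^1}(n)\big),\qquad x\in D^0.
\]
When $D$ is split, this is $\QQ_h$. Let $C_h$ be the smooth projective curve with function field $\kk(v)(\sqrt{h(v,1)})$.

\begin{theorem}[see Section \ref{sec:proofs} for the proof]\label{th:rational}
Let $\QQ_g$ be a member of family {\rm(h)} over $\bk$.
\begin{enumerate}[$(i)$]
\item Every $\kk$-form of $\QQ_g$ with a $\kk$-point is isomorphic to some $\QQ_{D,h}$, with $h$ in the $\GL_2(\bk)$-orbit of $g$. We have $\QQ_{D,h}\simeq\QQ_{D',h'}$ if and only if $D\simeq D'$ and $h'=\lambda^2\,h\circ\varphi$ for some $\lambda\in\kk^*$ and $\varphi\in\GL_2(\kk)$.
\item Such a form $\QQ_{D,h}$ is rational if and only if $D$ splits over $\kk(C_h)$.
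\end{enumerate}
\end{theorem}

Suppose that $h$ has exactly four roots of odd multiplicity and that one of them is defined over $\kk$. After removing square factors and changing coordinates, we may assume that $h$ is a quartic form and that $h(u):=h(u,1)$ is a monic separable cubic. The curve $C_h$ then has a $\kk$-point, so $\QQ_{D,h}$ is rational only when $D$ is split. Stable rationality behaves differently.

\begin{theorem}[see Section \ref{sec:proofs} for the proof]\label{th:stable}
Let $h\in\kk[u]$ be a monic separable cubic. Let $X=\QQ_{D,h}$, with affine equation $x^2=h(u)$, and let $C$ be the elliptic curve $w^2=h(v)$. The following are equivalent.
\begin{enumerate}[$(i)$]
\item $X$ is stably rational.
\item $X$ is retract rational.
\item $X$ is universally $\mathrm{CH}_0$-trivial.
\item The function $v-u$ is a reduced norm of $D\otimes\kk(X\times C)$.
\end{enumerate}
\end{theorem}

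Condition (iv) comes from \cite{CTP}, where it is shown to be equivalent to (iii) under an additional hypothesis on $h$. The new implication is (iv)$\Rightarrow$(i).

\begin{corollary}[see Section \ref{sec:proofs} for the proof]\label{cor:real}
Let $g\in\R[u_0,u_1]$ be a form of even degree with at least four complex roots of odd multiplicity.
\begin{enumerate}[$(i)$]
\item $\mathcal T_g$ is rational if and only if $g\geq0$ on $\R^2$.
\item If $g$ has exactly four roots of odd multiplicity, then $\mathcal T_g$ is stably rational if and only if $g\ge0$ or exactly two of these roots are real.
\end{enumerate}
In particular, for every positive quadratic polynomial $p$, the threefold $x^2+y^2+z^2=u\,p(u)$ is stably rational over $\R$ and rational over $\CC$, but not rational over $\R$.
\end{corollary}

\begin{corollary}[see Section \ref{sec:proofs} for the proof]\label{cor:groups}
For each rational form $X$ in Theorems \ref{th:others} and \ref{th:rational}, the group $\Aut^\circ(X)$ is a maximal connected algebraic subgroup of $\Bir(\p^3_\kk)$.
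\end{corollary}

\begin{remark}\leavevmode
\begin{itemize}
\item The condition that $5$ be a reduced norm holds for every quaternion algebra over a local field or a number field. It fails for the algebra $(s,t)$ over $\Q(s,t)$.
\item For the forms in family (h) not covered by Theorem \ref{th:stable}, we have no general criterion for stable rationality. Example \ref{ex:six} gives stably rational irrational forms with six singular fibers.
\item We do not claim that Corollary \ref{cor:groups} gives all maximal connected algebraic subgroups of $\Bir(\p^3_\kk)$.
\end{itemize}
\end{remark}

\section{Preliminaries}

\subsection{Notation}
Let $\Gamma=\mathrm{Gal}(\bk/\kk)$. The $\kk$-forms of a projective $\kk$-variety $X$ are classified by $H^1(\Gamma,\Aut(X_{\bk}))$. Weil restriction is denoted by $\fR$. The set $H^1(\Gamma,\PGL_2(\bk))$ classifies quaternion algebras $D$. We write $\mathrm{SB}(D)$ for the conic of $D$, and $\Nrd(a)=a\bar a$ for its reduced norm. For $x\in D^0$ we have $x^2=-\Nrd(x)$.

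\subsection{Quadratic forms}
We use three classical facts; see \cite{Lam}.
\begin{itemize}
\item An anisotropic quadratic form stays anisotropic over extensions of odd degree (Springer).
\item For a non-square $c$, the algebra $D$ splits over $\kk(\sqrt c)$ if and only if $c=x^2$ for some $x\in D^0$.
\item A non-negative polynomial in $\R[u,v]$ is a sum of four squares in $\R(u,v)$ (Hilbert, Pfister).
\end{itemize}

\section{Forms of the Mori fiber spaces outside family (h)}\label{sec:others}

\begin{proposition}\label{prop:trivial}
In family {\rm(a)} with $a\geq1$, and in families {\rm(b), (c), (e), (f), (g), (i), (k), (l)}, a $\kk$-form $X$ with a smooth $\kk$-point is trivial.
\end{proposition}

\begin{proof}
Except for (f), (k) and (l), this is \cite[Theorem 1.7]{TZ}. In these three cases $X_{\bk}$ is toric with free class group. The group $\Gamma$ acts trivially on the class group: it has rank one for (k) and (l), and $\Aut(\mathcal W_b)$ is connected \cite[Proposition 4.11]{TZ}.

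The smooth locus of $X$ has a $\kk$-point and no non-constant invertible function, so every divisor class descends to $\kk$. The Cox ring of $X$ is therefore a $\kk$-form of a graded polynomial ring. A minimal set of homogeneous generators shows that it is a polynomial ring with the same degrees. Hence $X$ is the trivial form.
\end{proof}

\begin{proposition}\label{prop:F0}
The $\kk$-forms of $(\p^1)^m$ with a $\kk$-point are the $\fR_{K/\kk}(\p^1)$, with $K$ \'etale of degree $m$. Let $b\ge1$. If $|c|<b$, the only form of $\mathcal F_0^{b,c}$ with a $\kk$-point is trivial. If $|c|=b$, there is exactly one such form for each quadratic \'etale algebra $K$. All these forms are rational.
\end{proposition}

\begin{proof}
Since $\Aut((\p^1)^m)=\PGL_2^m\rtimes\mathfrak S_m$, the forms are the Weil restrictions of conics over \'etale algebras $K$ of degree $m$. Such a form has a $\kk$-point exactly when the conic is $\p^1_K$.

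We have $\mathcal F_0^{b,c}=\p(\OO(b,0)\oplus\OO(0,c))$ over $\p^1\times\p^1$. Its automorphisms preserve this bundle structure, and can exchange the two rulings of the base only if $|c|=b$ \cite[Proposition 4.3]{TZ}. A form $X$ with a $\kk$-point is thus a smooth conic bundle over $S=\fR_{K/\kk}(\p^1)$, with $K$ split if $|c|<b$. Its Brauer class lies in $\Br(S)=\Br(\kk)$ and vanishes at a $\kk$-point. So $X=\p(\mathcal V)$ for a vector bundle $\mathcal V$, and $X$ is rational.

There is a vector bundle $\mathcal V_0$ on $S$ with the same geometric projectivization. If $|c|<b$, take $\OO(b,0)\oplus\OO(0,c)$. If $c=-b$, take $\OO\oplus\OO(b,b)$. If $c=b$, take the direct image of $\OO(b,0)$ from $S_K$. Then $\mathcal V_{\bk}\simeq\mathcal V_{0,\bk}\otimes\mathcal L$. Taking determinants shows that the class of $\mathcal L$ is $\Gamma$-invariant, so $\mathcal L$ descends to $S$. By the Noether--Deuring theorem, $\mathcal V\simeq\mathcal V_0\otimes\mathcal L$.
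\end{proof}

\begin{proposition}\label{prop:S}
Every $\kk$-form of $\mathcal S_b$, $Q_3$ or $Y_5$ with a $\kk$-point is rational, and these forms are parametrized as in Theorem \ref{th:others}.
\end{proposition}

\begin{proof}
The forms of $\mathcal S_1$ are the varieties of Borel subgroups of adjoint groups of type $A_2$. There is a $\kk$-point exactly when the group is quasi-split, and the big cell is then an affine space. Quasi-split groups of this type correspond to quadratic \'etale algebras.

For $b\geq2$ we have $\Aut(\mathcal S_b)=\PGL_2$ \cite[Proposition 4.7]{TZ}. By definition $\mathcal S_b=\p(\mathcal V)$, where $\mathcal V$ is the direct image of $\OO(-b-1,0)$ under the double cover $\p^1\times\p^1\to\p^2$. This bundle is $\SL_2$-equivariant, and $-1$ acts on it by $(-1)^{b+1}$. The twist of $\mathcal S_b$ by $D$ is a conic bundle over $\p(D^0)$. If $b$ is odd, $\mathcal V$ itself can be twisted, so the form is rational. If $b$ is even, $\mathcal V\otimes\kk^2$ twists to a bundle of $D$-modules of rank one. The fiber over every $\kk$-point is then $\mathrm{SB}(D)$, so only the trivial form has a $\kk$-point.

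The forms of $Q_3$ are quadrics, since $\Aut(Q_3)=\SO_5$. The isotropic ones are rational. By Witt cancellation they correspond to similarity classes of ternary forms, hence to quaternion algebras. Finally, $\Aut(Y_5)=\PGL_2$, and all forms of $Y_5$ are rational \cite[Theorem 1.1]{KP}; see also \cite{DK}.
\end{proof}

As $\Aut(\MU)=\PGL_2$, the forms of $\MU$ are its twists $X_D$ by quaternion algebras; compare \cite[Section 5]{IKTT}. Such a form is rational if and only if it has a $\kk$-point \cite[Theorem 1.1]{KP}.

\begin{proposition}\label{prop:MU}
The form $X_D$ has a $\kk$-point if and only if $5\in\Nrd(D)$.
\end{proposition}

\begin{proof}
Let $G=\SO(D^0,\Nrd)$. By \cite{MU}, the complement of the open orbit of $\MU$ consists of the orbits of the binary forms $x^{11}y$ and $x^{12}$. Each of these maps equivariantly to $\p^1$. So a $\kk$-point of $X_D$ outside the open orbit forces $D$ to be split. The stabilizers on the open orbit are icosahedral and self-normalizing. Hence the $\kk$-points of the open orbit correspond to the $\Gamma$-stable icosahedral subgroups of $G(\bk)$.

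Call \emph{frame} an unordered triple of mutually orthogonal non-isotropic lines in $D^0\otimes\bk$. Frames correspond to Klein four-subgroups of $G(\bk)$. An icosahedral group contains five such subgroups, and each of them lies in exactly two icosahedral groups. In an orthonormal basis adapted to the frame, these two are the rotation groups of the icosahedra whose vertices are the cyclic permutations of $(0,\pm1,\pm\phi)$, for $\phi=(1\pm\sqrt5)/2$. Sign changes of the coordinates preserve each of the two groups, and transpositions exchange them. This gives the following rule.

\smallskip
\noindent$(*)$ An element of $\Gamma$ that preserves a frame preserves each of its two icosahedral groups if and only if it multiplies $\sqrt5$ by the sign of its permutation of the three lines.
\smallskip

If $\sqrt5\in\kk$, any orthogonal basis of $D^0$ gives a $\kk$-point, and $5$ is a reduced norm. So assume $\sqrt5\notin\kk$. Let $y\in D^0$ have reduced norm $c\ne0$. The form $\Nrd$ on $D^0$ has determinant $1$, so $y^\perp$ has an orthogonal basis $e_1,e_2$ with $\Nrd(e_2)=c\Nrd(e_1)$. A pair of distinct lines in $y^\perp$ conjugate over $\kk(\sqrt5)$ is spanned by vectors $(s\pm t\sqrt5)e_1+e_2$ with $t\neq0$. These are orthogonal if and only if $s^2+c=5t^2$, that is, $\Nrd((s+y)/t)=5$.

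If $5=\Nrd(s+y)$, then $c=5-s^2\ne0$. Taking $t=1$ gives a frame, and $(*)$ gives a $\kk$-point.

Conversely, suppose there is a $\Gamma$-stable icosahedral group. After an extension of odd degree, one of its five frames is stable, and so is one line $\kk y$ of that frame. By $(*)$ the other two lines are conjugate over $\kk(\sqrt5)$. Thus $5$ is a reduced norm over this extension, and hence over $\kk$ by Springer's theorem.
\end{proof}

\section{Forms of Umemura quadric fibrations}

\begin{proposition}\label{prop:forms}
Assertion {\rm(i)} of Theorem \ref{th:rational} holds.
\end{proposition}

\begin{proof}
By \cite[Proposition 4.15 and its proof]{TZ}, the fibration $\QQ_g\to\p^1$ is intrinsic. Its group of automorphisms over $\p^1$ is $\PGL_2\times\Z/2\Z$, where the second factor changes the sign of $x_3$. A form $X$ therefore fibers over a conic, which is $\p^1_\kk$ when $X(\kk)\ne\varnothing$.

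The divisor of $g$ is intrinsic too. Its support is the set of singular fibers, and a multiplicity $r$ is read from the local equation $x_0^2-x_1x_2=t^r$ at the vertex of the fiber. So this divisor descends to the divisor of a form $h_0\in\kk[u_0,u_1]$, and $X$ is a form of $\QQ_{h_0}$ over $\p^1_\kk$. Such forms are classified by pairs $(D,\lambda)$ with $\lambda\in\kk^*/\kk^{*2}$, and the pair $(D,\lambda)$ gives $\QQ_{D,\lambda h_0}$. An arbitrary isomorphism covers an element of $\PGL_2(\kk)$, which yields the isomorphism criterion.
\end{proof}

\begin{lemma}\label{lem:section}
Let $X=\QQ_{D,h}$ be a form of a member of family {\rm(h)}. If $D$ splits over $\kk(C_h)$, then $X$ is rational. If it does not, every curve on $X$ defined over $\kk$ has even degree both on a fiber $F$ and on the divisor $H=\{x_3=0\}$.
\end{lemma}

\begin{proof}
The generic fiber of $X\to\p^1$ has a rational point if and only if $D$ splits over $\kk(C_h)$. In that case it is rational over $\kk(\p^1)$. Otherwise all its closed points have even degree, by Springer's theorem. Moreover $D$ is then not split, so all closed points of $H\simeq\mathrm{SB}(D)\times\p^1$ have even degree.
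\end{proof}

\section{Stably rational forms of Umemura quadric fibrations}\label{sec:stable}

In this section $h$, $X$ and $C$ are as in Theorem \ref{th:stable}.

\subsection{A variety of solutions of a norm equation}
Let $\infty$ be the origin of $C$, and write $\mathcal F(n)=\mathcal F\otimes\OO_C(n\infty)$. Put $A=\kk[v,w]/(w^2-h(v))$ and $A_n=H^0(C,\OO_C(n))\subset A$. For $n\ge1$ we have $\dim A_n=n$; in particular $A_1=\kk$.

An element $a\in D\otimes A_n$ is \emph{monic of order $n$} if $(v/w)^na$ takes the value $1$ at $\infty$. For instance, $v$ is monic of order $2$. We write an element $p\in D\otimes A$ as $p_0(v)+p_1(v)w$, with $p_0,p_1\in D[v]$.

Fix $n\geq2$. Let $Z$ be the $\kk$-scheme of tuples $(u,x,a,p)$, where $u$ is a scalar, $x$ is a pure quaternion, $a$ and $p$ are monic of orders $n$ and $n+1$, and
\begin{equation}\label{eq:Z}
x^2=h(u),\qquad p_0(u)+p_1(u)x=0,\qquad \Nrd(p)=(v-u)\Nrd(a).
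\end{equation}
Let $Z^\circ\subset Z$ be the open subset where $p_1(u)$ is invertible and all zeros of $\Nrd(p)$ on $C$ are simple.

\begin{lemma}\label{lem:first}
Every integral subvariety of $Z^\circ$ of dimension $6n-4$ is rational.
\end{lemma}

\begin{proof}
The monic elements $a$ of order $n$ form an affine space of dimension $4n-4$. Let $U$ be the open subset where the zero scheme $T_a$ of $\Nrd(a)$ is reduced. We may assume that $Z^\circ$, and hence $U$, is non-empty. The schemes $T_a$ form an \'etale cover $T\to U$ of degree $2n$. Set
\[
B=\fR_{T/U}(\mathrm{SB}(D)\times T).
\]
After splitting $D$, a geometric point of $B$ consists of an element $a\in U$ and a line in $\bk^2$ for each point of $T_a$. The kernels of $a$ along $T_a$ define a section of $B\to U$. So the generic fiber of $B\to U$ is a Weil restriction of $\p^1$, and $B$ is rational of dimension $6n-4$.

On $Z^\circ$, the matrix $p$ has rank one along $T_a$. This gives a morphism
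\[
Z^\circ\longrightarrow B,\qquad(u,x,a,p)\longmapsto(a,\ \ker p|_{T_a}).
\]
As the characteristic is zero, it is enough to show that this morphism is injective on geometric points.

Suppose that $(u,x,a,p)$ and $(u',x',a,p')$ have the same image. Put $d=p'-p\in D\otimes A_n\otimes\bk$. Along $T_a$ the image of $\bar p$ is the kernel of $p$, so $d\bar p$ vanishes there. Thus $d\bar p=\Nrd(a)\,c$ with $c\in D\otimes A\otimes\bk$. The pole of $c$ at $\infty$ has order at most $(2n+1)-2n=1$, so $c$ is constant.

Multiplying on the right by $p$ gives $(v-u)d=cp$. Hence $c\,p_1(u)=0$, so $c=0$ and $p'=p$. Finally, \eqref{eq:Z} determines $u$ from $a$ and $p$, and then $x=-p_1(u)^{-1}p_0(u)$.
\end{proof}

\begin{lemma}\label{lem:second}
Assume that $v-u$ is a reduced norm of $D\otimes\kk(X\times C)$. For $n$ large, $Z^\circ$ contains an integral subvariety birational to $X\times\A^{6n-7}$.
\end{lemma}

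\begin{proof}
We work over $K=\kk(X)$, with $(u,x)$ the generic point of $X$, and study the fiber of $Z$ over this point.

\smallskip
\textbf{Step 1: a quadratic bundle.} Let $Y_0\subset C_K$ be the reduced divisor $\{v=u\}$, of degree $2$. The condition $p_0(u)+p_1(u)x=0$ defines a sheaf of left ideals $\mathcal I\subset D\otimes\OO_{C_K}$, whose quotient has length $4$ and is supported on $Y_0$. The element $w-x$ satisfies this condition, and $\Nrd(w-x)=h(v)-h(u)$ vanishes simply along $Y_0$. Comparing lengths, we see that $w-x$ generates $\mathcal I$ near $Y_0$. Therefore
\[
\mathcal W=(D\otimes\OO)\oplus\mathcal I(1),\qquad q(a,p)=\frac{\Nrd(p)}{v-u}-\Nrd(a)
\]
is a bundle of rank $8$ and degree $0$, with an $\OO$-valued quadratic form that is non-degenerate at every point.

Let $S\subset H^0(\mathcal W(n))$ be the set of pairs $(a,p)$ that are monic of orders $n$ and $n+1$. For large $n$ it is an affine space under $H^0(\mathcal W(n-1))$, of dimension $8n-8$. The leading terms cancel in $q$, so $q$ maps $S$ to $H^0(\OO(2n-1))$. The fiber of $Z$ is $\{s\in S\mid q(s)=0\}$.

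Choose $\rho$ with $\Nrd(\rho)=v-u$. The graph of $a\mapsto a\rho$ is totally isotropic at the generic point of $C_K$. Its saturation $\Lambda\subset\mathcal W$ is a totally isotropic subbundle of rank $4$, and $\mathcal W/\Lambda\simeq\Lambda^\vee$.

In the fiber at $\infty$, the vectors $(1,1)$ and $(1,-1)$ are not orthogonal. Replacing $\rho$ by $-\rho$ if needed, we may thus assume $(1,1)\notin\Lambda_\infty$. Write $s^\flat\in H^0(\Lambda^\vee(n))$ for the image of $s\in S$; it does not vanish at $\infty$. For large $n$, these images fill an affine space $S^\flat$ under $H^0(\Lambda^\vee(n-1))$, of dimension $4n+O(1)$.

\smallskip
\textbf{Step 2: a vanishing statement.} For large $n$ the bundle $\Lambda^\vee(n-1)$ is globally generated, so a general $s^\flat$ vanishes nowhere. It then gives an exact sequence
\[
0\to\mathcal K\to\Lambda(n-1)\xrightarrow{\ s^\flat\ }\OO(2n-1)\to0 .
\]
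We claim that, for $n$ large and $s^\flat$ general, $H^1(\mathcal K(-Y))=0$ for all effective divisors $Y$ of degree at most $2$ on $C_{\overline K}$.

If this fails, Serre duality gives a line bundle quotient of $\mathcal K$ of degree at most $2$. The quotient of $\Lambda(n-1)$ by its kernel is a bundle $\mathcal G(n-1)$ of rank $2$ and degree at most $2n+1$. So $\mathcal G$ is a quotient bundle of $\Lambda$ of rank $2$ and degree at most $3$, and $s^\flat\in H^0(\mathcal G^\vee(n))$. Such quotients form a bounded family that does not depend on $n$. Hence the sections $s^\flat$ concerned lie in a subset of dimension at most $2n+O(1)$. This proves the claim.

\smallskip
\textbf{Step 3: a rational component.} For $\lambda\in H^0(\Lambda(n-1))$ we have
\[
q(s+\lambda)=q(s)+s^\flat(\lambda).
\]
The equation $q=0$ is therefore affine-linear on the fibers of $S\to S^\flat$. Its linear part is surjective when $H^1(\mathcal K)=0$. Over a dense open subset of $S^\flat$ on which Step 2 applies, the solutions thus form an affine bundle $\Omega$. This variety is smooth and $K$-rational, of dimension $(8n-8)-(2n-1)=6n-7$.

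\smallskip
\textbf{Step 4: $\Omega$ meets $Z^\circ$.} This can be checked over $\overline K$. The tangent space to $\Omega$ at $s$ is $H^0(\mathcal T)$, where $\mathcal T\subset\mathcal W(n-1)$ is the orthogonal of $s$. The bundle $\mathcal T$ is an extension of $\Lambda^\vee(n-1)$ by $\mathcal K$. So $H^1(\mathcal T(-Y))=0$ for every effective divisor $Y$ of degree $2$. If $\infty\notin Y$, restriction to $Y$ is then a smooth morphism from $\Omega$ to the smooth irreducible variety of nowhere vanishing isotropic sections of $\mathcal W|_Y$.

Take first $Y=Y_0$. Consider the open conditions that $p_1(u)$ be invertible and that $\Nrd(a)$ have no zero on $Y_0$. They hold for $p=w-x$ and any $a$ with $\Nrd(a)=h'(u)$ on $Y_0$. Hence they hold for general $s\in\Omega$.

Take next $Y=2y$, for a point $y\ne\infty$ outside $Y_0$. The target is the tangent bundle of the punctured cone $\{\det p=\det a\}$ in the space of pairs of $2\times2$ matrices. The divisor $\{\det a=0\}$ of this cone is smooth where $a\ne0$ and $p\ne0$, so it is reduced. The jets on which $\det a$ vanishes to order two therefore have codimension $2$. As $y$ moves in a curve, $\Nrd(a)$ has only simple zeros for general $s$. The same then holds for $\Nrd(p)=(v-u)\Nrd(a)$.

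The closure in $Z^\circ$ of the generic point of $\Omega$ is the required subvariety.
\end{proof}

\subsection{The norm condition}
The next lemma is a variant of an argument in \cite[Section 3]{CTP}.

\begin{lemma}\label{lem:necessary}
If $X$ is universally $\mathrm{CH}_0$-trivial, then $v-u$ is a reduced norm of $D\otimes\kk(X\times C)$.
\end{lemma}

\begin{proof}
Let $L=\kk(C)$ and $\xi=(v-u)\cup[D]\in H^3(L(X),\Z/2\Z)$. The divisor of $v-u$ on $X_L$ is supported on the fibers $u=v$ and $u=\infty$. We have $\Nrd(w-x)=0$ on the first and $\Nrd(x)=0$ on the second, so $D$ splits over both function fields. Hence $\xi$ is unramified over $L$. By \cite[Theorem 2.11]{Mer}, universal $\mathrm{CH}_0$-triviality implies that it comes from a class $\xi_0\in H^3(L,\Z/2\Z)$.

Choose $y\in D^0$ with $c=y^2\ne0$. In $L((t))$, the element $h(ct^{-2})$ is $c$ times a square, so $X$ has an $L((t))$-point with $u=ct^{-2}$. At this point $v-u$ is $-c=\Nrd(y)$ times a square. Thus $\xi_0$ vanishes over $L((t))$, and so $\xi_0=0$. By \cite[Theorem 12.2]{MeSu}, the vanishing of $\xi$ means that $v-u$ is a reduced norm.
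\end{proof}

\begin{lemma}\label{lem:realnorm}
Let $\kk=\R$, let $D$ be Hamilton's quaternions, and let $h=u\,p(u)$ with $p$ positive on $\R$. Then $v-u$ is a reduced norm of $D\otimes\R(X\times C)$.
\end{lemma}

\begin{proof}
As in \cite{CTP} we use a difference quotient, but we first modify $h$ by a square. Put $H(u)=u^{2N}h(u)$. For large $N$, the derivative $H'=u^{2N}((2N+1)p+up')$ is non-negative. So the polynomial $(H(v)-H(u))/(v-u)$ is non-negative. It is a sum of four squares in $\R(u,v)$, hence a reduced norm. On the other hand, $H(v)-H(u)=\Nrd(v^Nw-u^Nx)$. The quotient $v-u$ of these two reduced norms is a reduced norm.
\end{proof}

The integer $N$ is unbounded as $p$ varies. This use of the archimedean property is unavoidable, by the examples of \cite{BP}.

\begin{example}\label{ex:six}
Let $\lambda\in\R\setminus\{0,1\}$ and consider
\[
x^2+y^2+z^2=(u^3+1)(u^3+\lambda^3).
\]
Put $z=t(u^3+\lambda^3)$, and remove the factor $u^2-\lambda u+\lambda^2$, which is a sum of two squares. We obtain the surface $x^2+y^2=(u+\lambda)P(u)$ over $\R(t)$, with $P=(1-t^2)u^3+1-\lambda^3t^2$. The cubic $P$ is irreducible, and its discriminant is $-1$ modulo squares.

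Sending $-\lambda$ to infinity gives a surface $x^2-\delta y^2=P_1(u)$, where $P_1$ is an irreducible cubic of discriminant $\delta$. Such a surface is stably rational by \cite[Th\'eor\`eme 1]{BCSS}. So the threefold is stably rational over $\R$. It is not rational, by Corollary \ref{cor:real}(i).
\end{example}

\section{An obstruction to rationality}\label{sec:obstruction}

This section is devoted to the following result.

\begin{theorem}\label{th:obstruction}
Let $\kk\subseteq\CC$. Let $X$ and $X'$ be smooth projective geometrically connected threefolds, over $\kk$ and $\R$ respectively. Assume the following.
\begin{enumerate}[\rm(a)]
\item $X_\CC$ and $X'_\CC$ are fibers of a smooth projective family over a connected base. The family carries relatively ample line bundles $\mathcal L_1,\dots,\mathcal L_e$ that give a basis of $H^2(X(\CC),\R)$. Their restrictions to $X_\CC$ are defined over $\kk$, and their restrictions to $X'_\CC$ are defined over $\R$.
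\item The class of every curve on $X$ defined over $\kk$ lies in $2H_2(X(\CC),\Z)$.
\item $X'(\R)$ has at least two connected components.
\end{enumerate}
Then $X$ is not rational.
\end{theorem}

Below, $(M,\omega)$ is a closed symplectic $6$-manifold, not necessarily connected, and cohomology has real coefficients. For $a>0$, we write $\langle\tau_{d_1}\gamma_1,\dots,\tau_{d_m}\gamma_m\rangle^M_a$ for the sum of the genus-zero descendant Gromov--Witten invariants over all classes of area $a$. This sum is finite by Gromov compactness.

\subsection{Closed subalgebras and blow-ups}

\begin{definition}
Let $R\subseteq H^{\rm even}(M)$ be a graded unital subalgebra containing $[\omega]$ and $c_1(M)$, such that $H^*(M)=R\oplus R^\perp$ for the Poincar\'e pairing. An invariant is \emph{mixed} if one insertion lies in $R^\perp$ and all the others lie in $R$. We call $R$ \emph{closed} if all mixed invariants $\langle\cdots\rangle_a^M$ vanish.
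\end{definition}

Let $i\colon Z\hookrightarrow M$ be a symplectic submanifold of codimension $2r$. Assume that $Z$ is finite, or that its components are surfaces with the same genus, area and normal degree. Let $\pi\colon\tM\to M$ be the blow-up of small size $\varepsilon$, and $j\colon E\hookrightarrow\tM$ the exceptional divisor. Thus $[\tilde\omega]=\pi^*[\omega]-\varepsilon[E]$. Put $P=\p(N_Z\oplus\CC)$ and $P'=\p(N_E\oplus\CC)$.

Each $N\in\{Z,E,P,P'\}$ is a disjoint union of copies of one connected manifold. Let $R_N\subseteq H^*(N)$ consist of the even classes that are the same on all copies. Then $R_N^\perp$ consists of the classes whose even parts add up to zero over the copies. Pull-backs and push-forwards under the natural maps between these four manifolds preserve both subspaces. We extend the word \emph{mixed} to relative invariants, using $R_E$ for the relative insertions.

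\begin{proposition}\label{prop:closed}
Let $R$ be closed, with $i^*R\subseteq R_Z$ and $i_*R_Z\subseteq R$. Then $\widetilde R=\pi^*R+j_*R_E$ is closed.
\end{proposition}

\begin{proof}
By adjunction, $i^*R^\perp\subseteq R_Z^\perp$ and $i_*R_Z^\perp\subseteq R^\perp$. The projection formula shows that $\widetilde R$ is a subalgebra orthogonal to $\pi^*R^\perp+j_*R_E^\perp$. These two spaces span $H^*(\tM)$, so the second is $\widetilde R^\perp$ and their sum is direct. Clearly $\widetilde R$ contains $[\tilde\omega]$ and $c_1(\tM)$.

\smallskip
\textbf{Step 1: the degeneration formula.} We use the symplectic cuts of $M$ into $\tM\cup_EP$ and of $\tM$ into $\tM\cup_EP'$. An insertion coming from $\gamma\in H^*(M)$ is extended by $\pi^*\gamma$ on $\tM$, and by the pull-back of $i^*\gamma$ on $P$ or $P'$. An insertion $i_*\theta$ or $j_*\delta$ is placed on the zero section of $P$ or $P'$, and extended by zero on $\tM$.

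The degeneration formula (\cite{LR}; see \cite[Section 3]{HLR}) expresses a genus-zero invariant as a finite sum over trees. The vertices carry relative invariants of the two pieces. Each edge carries a contact order $\mu$ and $\mu$ times the diagonal class of $E$. One divides by the order of the automorphism group of the tree.

The diagonal class lies in $R_E^{\otimes2}\oplus(R_E^\perp)^{\otimes2}$. Expand a mixed invariant accordingly. In a given term, start at the vertex holding the distinguished insertion, and follow edges of the second type as far as possible without turning back. The last vertex carries a mixed relative invariant. So \emph{every term has a mixed vertex}.

Mixed invariants of $(P,E)$ and $(P',E)$ vanish once summed over the copies. For an odd distinguished insertion this holds by parity, and for an even one by linearity.

\smallskip
\textbf{Step 2: fiber classes of $P$.} Consider $\mu$ times the class of a line in a fiber of $P\to Z$, with a single contact point. Without interior marking, the complex virtual dimension is $r\mu+1>\dim_\CC E$, so the invariants vanish. With one interior marking on the zero section $z\colon Z\to P$, the invariants define a map
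\[
T\colon H^*(Z)[\psi]\to\bigoplus_{\mu\geq1}H^*(E),\qquad
\int_ET(\theta\psi^d)_\mu\cup\delta=\mu\,\langle\tau_d(z_*\theta)\mid(\mu,\delta)\rangle^{P,E}.
\]
This map is $H^*(Z)$-linear, preserves parity, and is the same on all copies. Modulo the nilpotent ideal $H^{>0}(Z)$, it is the analogous map for $(\p^r,\p^{r-1})$.

Let $H$ be the hyperplane class of $\p^{r-1}$ and $0\le\nu<r$. The invariant $\langle\tau_d\,\pt\mid(\mu,H^\nu)\rangle$ of this pair is non-zero exactly when $d=r\mu-1-\nu$ \cite[Section 7]{HLR}. Every $d\geq0$ occurs for exactly one pair $(\mu,\nu)$. Hence $T$ is surjective. It maps $R_Z[\psi]$ onto $\bigoplus R_E$, and $R_Z^\perp[\psi]$ onto $\bigoplus R_E^\perp$.

\smallskip
\textbf{Step 3: relative invariants of $(\tM,E)$.} Consider the relative invariants with $m$ interior insertions $\tau_{d_\nu}\pi^*\gamma_\nu$ and $\ell$ contact points, summed over the classes $\beta$ with $\pi^*[\omega]\cdot\beta=a$. We claim that the mixed ones vanish.

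For a non-constant relative map, $a=\tilde\omega(\beta)+\varepsilon E\cdot\beta$ is positive. By Gromov compactness, only finitely many such values lie below a given bound. We may thus use induction on $(a,m,\ell)$ in lexicographic order.

Apply Step 1 to a mixed invariant
\[
\langle\tau_{d_1}\gamma_1,\dots,\tau_{d_m}\gamma_m,\tau_{e_1}i_*\theta_1,\dots,\tau_{e_\ell}i_*\theta_\ell\rangle_a^M=0 .
\]
Measure the area of each vertex by the pull-back of $[\omega]$. These areas add up to $a$. They are positive on $\tM$. On $P$ they are non-negative, and zero only for fiber classes.

By Step 1 and induction, a non-zero term has a mixed vertex on $\tM$ with area $a$, with all $m$ interior insertions, and with at least $\ell$ edges. All other vertices are then leaves on $P$ with fiber classes. By Step 2, each leaf carries at least one $\theta_\nu$. So there are exactly $\ell$ leaves, with one $\theta_\nu$ each. Summing these terms gives
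\[
\big\langle\tau_{d_1}\pi^*\gamma_1,\dots,\tau_{d_m}\pi^*\gamma_m\ \big|\ T(\theta_1\psi^{e_1}),\dots,T(\theta_\ell\psi^{e_\ell})\big\rangle_a^{\tM,E}=0 .
\]
The surjectivity statements of Step 2 now give the claim.

\smallskip
\textbf{Step 4: conclusion.} Apply the second cut to a mixed invariant of $\tM$. When the contact orders are fixed, fixing $\tilde\omega(\beta)$ amounts to fixing $\pi^*[\omega]\cdot\beta$. Every term has a mixed vertex, which vanishes by Step 1 or Step 3.
\end{proof}

\subsection{Real symplectic manifolds}
Now let $M$ be connected and simply connected, with an involution $\sigma$ such that $\sigma^*\omega=-\omega$. Fix a component $L$ of the fixed locus $M^\sigma$. For $b\in H_2(M,\Z)$, put $\bar b=-\sigma_*b$.

A disc with boundary on $L$ and its mirror image glue to a sphere, whose class we call a \emph{double}. Doubles form a subgroup containing every $b+\bar b$. For $s\in\Z/n\Z$, put $s^*=-1-s$. This involution has one fixed point if $n$ is odd, and none if $n$ is even.

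\begin{lemma}\label{lem:surfaces}
Let $g\ge0$, and let $(b_s)_{s\in\Z/n\Z}$ be classes of positive area with $b_{s^*}=\bar b_s$. Assume that $b_s$ is a double if $s=s^*$. Then there are disjoint connected embedded symplectic surfaces $Z_s$, of genus $g$ and class $b_s$, with $\sigma(Z_s)=Z_{s^*}$. Moreover, $Z_s$ meets $L$ if $s=s^*$.
\end{lemma}

\begin{proof}
Consider a map of positive area from a compact connected oriented surface to $M$, which is a symplectic immersion near the boundary. It is homotopic, relative to a collar, to a symplectic immersion. This follows from the relative form of Gromov's $h$-principle for isosymplectic immersions \cite[3.4.2]{Gro}; see \cite[Proposition 2.8]{Li} for closed surfaces. Indeed, the cohomological condition is met by choosing a suitable area form on the surface. A formal solution exists because $\mathrm{Sp}_6(\R)/\mathrm{Sp}_4(\R)$ is homotopy equivalent to $S^5$.

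For each pair $s\ne s^*$, apply this to a map of class $b_s$ from a closed surface of genus $g$.

For $s=s^*$, start with a disc whose double is $b_s$. Add $g$ holes, with boundaries mapped to contractible loops in $L$. We may take the $g+1$ boundary loops embedded and disjoint. A neighborhood of $L$ is identified with a neighborhood of the zero section of $T^*L$, with $\sigma$ acting by $-1$ on the fibers. Along each loop, choose a covector field that does not vanish on its tangent vector. With the appropriate sign, its small non-negative multiples give a symplectic collar, whose union with its mirror image is smooth. Apply the $h$-principle relative to these collars.

Since $2+3<6$ and $2+2<6$, a small perturbation makes the interiors of these surfaces avoid $M^\sigma$ and embed disjointly in $(M\setminus M^\sigma)/\sigma$. Adding the mirror images gives the $Z_s$.
\end{proof}

\begin{lemma}\label{lem:even}
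If $M^\sigma$ has at least two components, then $\langle\pt,\pt\rangle_a^M$ is an even integer for every $a>0$.
\end{lemma}

\begin{proof}
Choose $x$ and $y$ in different components of $M^\sigma$, and a generic compatible almost complex structure $J$ with $\sigma^*J=-J$. Call a simple $J$-sphere \emph{real} if its image is $\sigma$-invariant. Its domain then has an anti-holomorphic involution, whose fixed locus is empty or a circle.

The transversality arguments of \cite[Sections 3.2 and 3.4]{MS} perturb $J$ in a small ball around an injective point. They apply here, because the ball can be chosen disjoint from its mirror image and the perturbation extended by symmetry. For real spheres one works with equivariant maps, as in \cite{Wel}. The arguments also apply jointly to two spheres whose images are neither equal nor exchanged by $\sigma$. Evaluation at a real point of a real domain takes values in $M^\sigma$; at any other point it takes values in $M$.

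The spaces of unparametrized simple spheres with Chern number $c$ thus have real dimensions at most
\[
\begin{array}{|l|c|c|c|}
\hline
&\text{no constraint}&\text{through $x$, or through $y$}&\text{through $x$ and $y$}\\
\hline
\text{non-real}&2c&2c-4&2c-8\\
\text{real}&c&c-2&c-6\\
\hline
\end{array}
\]
The last entry uses that the image of the real circle cannot contain both $x$ and $y$.

Consider a stable map through $x$ and $y$ with Chern number $4$. Among its underlying simple spheres, either a non-real one with $c=4$ passes through both points, or two with $c=2$ pass through one point each. All others have $c=0$. With their constraints, all these spheres are isolated, and only one of them passes through $x$, and only one through $y$.

Suppose that the image is reducible. The sphere through $x$ then meets another sphere, at a point other than $x$ and $y$. That sphere is not its mirror image, since it misses $x$. The incidence lowers the dimension by $2$, $3$ or $1$, according as neither, one or both of the two domain points are real. So it does not occur.

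The stable maps of area $a$ that we count are therefore finitely many simple non-real spheres, cut out transversally. Each contributes $\pm1$, and $\sigma$ permutes them without fixed point.
\end{proof}

\subsection{Proof of Theorem \ref{th:obstruction}}
Suppose that $X$ is rational. By Hironaka's theorem there is a sequence
\[
X_N\to\cdots\to X_1\to X_0=X
\]
of blow-ups along smooth $\kk$-irreducible centers of dimension at most one, with a birational morphism $\rho\colon X_N\to\p^3_\kk$. Put $M_i=X_i(\CC)$ and $M_0'=X'(\CC)$. These manifolds are simply connected with torsion-free $H_2$, since $X_\CC$ is rational. We identify the homology of $M_0$ and $M'_0$ along a path in the family. By (a), $\bar b=b$ on $H_2(M_0',\Z)$.

Give $M_0$ and $M_0'$ K\"ahler forms in a class $\sum t_\nu c_1(\mathcal L_\nu)$ with $t_\nu>0$, the second one anti-invariant. Each $M_i$ then gets a K\"ahler form by blowing up with a small size $\varepsilon_i$. We choose the numbers $t_\nu,\varepsilon_i$ linearly independent over $\Q$.

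Let $n_l$ be the number of geometric components of the $l$-th center. Let $E_l=\sum_sE_{l,s}$ be its exceptional divisor, and $f_{l,s}$ the class of a line in a fiber of $E_{l,s}$. We use the same symbols for their pull-backs. Then
\[
H_2(M_i,\Z)=H_2(M_0,\Z)\oplus\bigoplus_{l\le i,\ s}\Z f_{l,s}.
\]

We construct by induction real symplectic blow-ups $M_N'\to\cdots\to M_0'$, of the same sizes, with the following properties.
\begin{enumerate}[(1)]
\item The components of the $l$-th center are indexed by $\Z/n_l\Z$, and $\sigma$ acts on them by $s\mapsto s^*$. The class $f'_{l,s}$ is a double if $s=s^*$.
\item The subspace $R_i\subset H^*(M_i\sqcup M_i')$ spanned by
\[
(\gamma,\gamma)\ \text{ for }\gamma\in H^{\rm even}(M_0),\qquad(E_l,E'_l)\ \text{ and }\ \Big(\sum_sf_{l,s},\sum_sf'_{l,s}\Big)\ \text{ for }l\leq i
\]
is a closed subalgebra.
\end{enumerate}
Doubles are taken with respect to the component over a fixed component of $X'(\R)$. The pull-back of a double is a double, since a disc can be moved off the center. For $i=0$, property (2) is the deformation invariance of Gromov--Witten invariants.

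Assume that $M_i'$ is constructed. Let $Z\subset X_i$ be the next center, with geometric components $Z_t$, $t\in\Z/n\Z$. If $Z$ is finite, let $Z'$ consist of $n$ points. We take them in conjugate pairs, with one real point on the chosen component if $n$ is odd.

If $Z$ is a curve, the $Z_t$ are conjugate under $\Gamma$. So they have the same genus $g$ and, by (a), the same image $b$ in $H_2(M_0,\Z)$. Write
\[
[Z_t]=b+\sum_{l,s}m^l_{t,s}f_{l,s},\qquad m^l_{t,s}=-E_{l,s}\cdot Z_t .
\]
By Galois invariance, the matrix $(m^l_{t,s})$ has constant row sums $r_l$ and constant column sums $c_l$. Thus $nr_l=n_lc_l$. With $d_l=\gcd(n,n_l)$, the number $r_ld_l/n_l$ is an integer. Define
\[
b'_t=b+\sum_l\frac{r_ld_l}{n_l}\sum_{s\equiv t\bmod d_l}f'_{l,s}\ \in H_2(M_i',\Z).
\]
The new coefficient matrices have the same row and column sums as the old ones. Equality of the row sums means that every degree-two class of $R_i$ takes the same value on all $[Z_t]$ and all $b'_t$. In particular their areas and Chern numbers agree. Equality of the column sums gives $([Z],\sum b'_t)\in R_i$.

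By construction $\overline{b'_t}=b'_{t^*}$. If $n$ is odd, then (b), applied to the push-forward of $Z$, shows that $nb$ is divisible by $2$. So is $b$, and $b$ is therefore a double. By (1), the class $b'_t$ with $t=t^*$ is then a double. Lemma \ref{lem:surfaces} provides an invariant union $Z'$ of surfaces of genus $g$ in the classes $b'_t$.

In both cases, blow up $Z'$ using a $\sigma$-equivariant tubular neighborhood, with $\varepsilon_{i+1}$ small enough for both $Z$ and $Z'$. The involution lifts. Its fixed locus is the real blow-up of the previous one, so the number of components is unchanged. If $n$ is odd, a real line in the fiber over a real point of $Z'$ gives (1).

Proposition \ref{prop:closed} applies to $Z\sqcup Z'\subset M_i\sqcup M_i'$, and the closed subalgebra it yields is $R_{i+1}$. For curves, this last point uses the relation $E^2=-\pi^*[Z]+\kappa\sum_tf_{i+1,t}$, which holds on both sides with the same normal degree $\kappa$. This completes the induction.

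Now $(\pt,\pt)\in R_N$ and $(\pt,-\pt)\in R_N^\perp$. Together with Lemma \ref{lem:even}, this gives
\[
\langle\pt,\pt\rangle_a^{M_N}=\langle\pt,\pt\rangle_a^{M'_N}\in2\Z\qquad\text{for all }a>0 .
\]

Choose two general points of $M_N$. The line joining their images in $\p^3$ lies in the open set over which $\rho$ is an isomorphism. Let $\ell\subset M_N$ be its preimage and $a$ the area of $\ell$. By our choice of the $t_\nu$ and $\varepsilon_i$, a class of area $a$ has the same degree as $\ell$ on every $\mathcal L_\nu$ and every $E_l$. These span $\Pic(X_N)\otimes\Q$, so such a class has degree one on $\rho^*\OO(1)$.

The image of a stable map of area $a$ through the two points therefore contains $\ell$. Comparing areas, the stable map is $\ell$ itself. As $\ell$ has normal bundle $\OO(1)^{\oplus2}$, we get $\langle\pt,\pt\rangle_a^{M_N}=1$. This is a contradiction. \qed

\section{Proofs of our main results}\label{sec:proofs}

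\begin{proof}[Proof of Theorem \ref{th:others}]
A stably rational variety has a smooth $\kk$-point. The rest follows from Propositions \ref{prop:trivial}--\ref{prop:MU} and, for $\MU$, from \cite[Theorem 1.1]{KP}. Note that the members of family (a) with $a=0$ all satisfy $|c|\le b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:rational}]
Part (i) is Proposition \ref{prop:forms}, and Lemma \ref{lem:section} gives the ``if'' direction of (ii).

Suppose that $X=\QQ_{D,h}$ is rational and that $D$ does not split over $\kk(C_h)$. Removing square factors of $h$ changes neither $C_h$ nor the birational class of $X$. So we may take $h$ separable of degree $2n\geq4$, and then $X$ is smooth. All the data descend to a finitely generated field, so we may assume $\kk\subseteq\CC$.

Let $X'=\mathcal T_{h'}$, where $h'$ has degree $2n$ and $2n$ distinct real roots. Then $X'(\R)$ has $n\ge2$ components. Both $X_\CC$ and $X_\CC'$ belong to the connected family of smooth hypersurfaces $q(x)=f(u_0,u_1)x_3^2$, with $q$ a non-degenerate ternary form and $f$ separable of degree $2n$.

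The fibers of $X_\CC\to\p^1$ are integral, and the generic fiber is a quadric with non-square discriminant. Hence $H^2(X(\CC),\Z)=\Pic(X_\CC)=\Z H\oplus\Z F$. Two independent ample line bundles on the ambient projective bundle give condition (a) of Theorem \ref{th:obstruction}. The group $H_2(X(\CC),\Z)$ is torsion-free and dual to $\Z H\oplus\Z F$, so Lemma \ref{lem:section} gives condition (b). Theorem \ref{th:obstruction} now contradicts the rationality of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stable}]
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) hold for all smooth projective varieties; see \cite[Section 1.1]{CTP}. Lemma \ref{lem:necessary} gives (iii)$\Rightarrow$(iv). If (iv) holds, Lemmas \ref{lem:first} and \ref{lem:second} show that $X\times\A^{6n-7}$ is rational for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:real}]
We have $\mathcal T_g=\QQ_{D,-g}$, with $D$ Hamilton's quaternions. This algebra splits over $\R(C_{-g})$ if and only if $g(v,1)$ is a sum of three squares in $\R(v)$, that is, if and only if $g\ge0$. So (i) follows from Theorem \ref{th:rational}.

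For (ii), we may assume that $g$ is a separable quartic. If it has no real root, then either $g\geq0$ or $\mathcal T_g$ has no real point. If it has four real roots, the real locus is disconnected, which rules out stable rationality. If it has two, a change of coordinates gives $-g(u,1)=u\,p(u)$, with $p$ monic, quadratic and positive. We conclude by Lemma \ref{lem:realnorm} and Theorem \ref{th:stable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
The group $\Aut^\circ(X_{\bk})$ is maximal by \cite[Theorem 1.1, Remark 1.2 and Proposition 11.2]{TZ}. Maximality over $\bk$ implies maximality over $\kk$ by \cite[Corollary 2.22]{TZ}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCSS} A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, P.~Swinnerton-Dyer, \emph{Vari\'et\'es stablement rationnelles non rationnelles}, Ann. of Math. 121 (1985), 283--318.
\bibitem{BP} O.~Benoist, A.~Pirutka, \emph{On the rationality of some real threefolds}, arXiv:2412.13624.
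\bibitem{BFT} J.~Blanc, A.~Fanelli, R.~Terpereau, \emph{Connected algebraic groups acting on three-dimensional Mori fibrations}, arXiv:1912.11364.
\bibitem{CTP} J.-L.~Colliot-Th\'el\`ene, A.~Pirutka, \emph{Certaines fibrations en surfaces quadriques r\'eelles}, arXiv:2406.00463.
\bibitem{DK} A.~Dubouloz, T.~Kishimoto, \emph{Cylinders in Mori fiber spaces: forms of the quintic del Pezzo threefold}, arXiv:1805.05679.
\bibitem{Gro} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{HLR} J.~Hu, T.-J.~Li, Y.~Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008), 231--275.
\bibitem{IKTT} T.~Ito, A.~Kanemitsu, T.~Takamatsu, Y.~Tanaka, \emph{Fano threefolds of genus 12 with large automorphism group in positive and mixed characteristic}, arXiv:2601.10106.
\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev, T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
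\bibitem{KP} A.~Kuznetsov, Yu.~Prokhorov, \emph{Rationality of Fano threefolds over non-closed fields}, arXiv:1911.08949.
\bibitem{Lam} T.~Y.~Lam, \emph{Introduction to quadratic forms over fields}, Amer. Math. Soc., 2005.
\bibitem{LR} A.-M.~Li, Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001), 151--218.
\bibitem{Li} T.-J.~Li, \emph{Existence of symplectic surfaces}, arXiv:0812.4929.
\bibitem{MP} D.~Maulik, R.~Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006), 887--918.
\bibitem{MS} D.~McDuff, D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{Mer} A.~Merkurjev, \emph{Unramified elements in cycle modules}, J. Lond. Math. Soc. 78 (2008), 51--64.
\bibitem{MeSu} A.~Merkurjev, A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1011--1046.
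\bibitem{MU} S.~Mukai, H.~Umemura, \emph{Minimal rational threefolds}, Lecture Notes in Math. 1016, Springer, 1983, 490--518.
\bibitem{TZ} R.~Terpereau, S.~Zimmermann, \emph{Real forms of Mori fiber spaces with many symmetries}, arXiv:2403.14493.
\bibitem{Ume} H.~Umemura, \emph{On the maximal connected algebraic subgroups of the Cremona group II}, Adv. Stud. Pure Math. 6 (1985), 349--436.
\bibitem{Wel} J.-Y.~Welschinger, \emph{Enumerative invariants of strongly semipositive real symplectic six-manifolds}, arXiv:math/0509121.
\end{thebibliography}

\end{document}
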